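# Sharp eigenvalue ratios under nonnegative Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\lambda_k\le k^2\lambda_1$ for every $k$, both for the Neumann eigenvalues of bounded convex domains and on compact weighted manifolds of nonnegative Bakry–Émery Ricci curvature. The constant is optimal for every $k$ and in every dimension, and equality forces a product structure. For convex domains this settles a conjecture previously known only for $k\le3$. We also prove $\lambda_{k+1}\le4\lambda_k$, and $\lambda_k\le C(k/l)^2\lambda_l$ for all $k\ge l\ge1$, with $C$ independent of the dimension.

## 1. Introduction

Throughout, $(M,\mu)$ is of one of two types.

* **(R)** $M$ is a compact connected smooth Riemannian manifold whose boundary is empty or has nonnegative second fundamental form. The measure is $\mu=e^{-V}\mathrm{vol}$, with $V$ smooth and $\mathrm{Ric}+\nabla^2V\ge0$.
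* **(C)** $M\subset\mathbb R^n$ is a bounded open convex set, $V=0$, and $\mu$ is Lebesgue measure.

Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $-L$, where $L=\Delta-\nabla V\cdot\nabla$, with Neumann conditions if there is a boundary.

The first eigenvalue is governed by a one-dimensional model: $\lambda_1\ge\pi^2/\operatorname{diam}(M)^2$, as shown by Payne–Weinberger [PW] for convex domains and by Zhong–Yang [ZY] for manifolds. Andrews and Clutterbuck [AC] gave a short proof of the sharp model comparison for $\lambda_1$ under any lower Ricci bound. We show that the interval also governs the rest of the spectrum: every eigenvalue of $M$ is at most the corresponding eigenvalue of the interval with the same $\lambda_1$.

### Previous results

For convex domains, the question whether $\lambda_2\le4\lambda_1$ goes back to Ashbaugh–Benguria [AB2]; see also [As, Problem 10] and the partial planar results in [AH]. It is recorded in [AIM, Conjecture 3.2], where it is attributed to Henrot, together with the general conjecture
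$$\lambda_k\le k^2\lambda_1\qquad\text{for all }k.$$
Tang and Zhang [TZ] recently proved the cases $k=2,3$ and left $k\ge4$ open.

For general $k$, Funano and Shioya [FS] found the first dimension-free bound $\lambda_k\le C_k\lambda_1$. Funano [F1] obtained $C_k=e^{ck}$, and Liu [Liu] obtained $C_k=(16e/(e-1))^2k^2\approx641k^2$.

For other ratios, the best bounds we know of depend on the dimension. On convex domains in $\mathbb R^n$, Funano proved $\lambda_{k+1}\le Cn^4\lambda_k$ [F2] and $\lambda_k\le Cn^{10}(k/l)^2\lambda_l$ for $k\geq l$ [F3].

### New results

**Theorem 1.** *In cases (R) and (C),*
$$\lambda_k\le k^2\lambda_1\qquad\text{for every }k\ge1.$$
*If equality holds for some $k\ge2$, there is a first eigenfunction $u$ for which $|\nabla u|^2+\lambda_1u^2$ is constant. Moreover, for $k\ge2$:*

* *In case (R), equality implies that the open dense set $\{\nabla u\ne0\}$ is isometric to a product $(0,\pi/\sqrt{\lambda_1})\times M'$, with $V$ independent of the first factor.*
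* *In case (C), equality holds if and only if $M$ is an interval or is congruent to a right cylinder $(0,\ell)\times M'$ with $\lambda_1(M')\ge k^2\pi^2/\ell^2$.*

Thin boxes attain equality. So do the closed manifolds $(S^1\times S^{n-1}(\varepsilon))/\!\sim$ for small $\varepsilon$, where $S^1=\mathbb R/2\pi\mathbb Z$ and $(x,y)\sim(-x,-y)$. Their low eigenfunctions are the functions $\cos jx$.

**Theorem 2.** *In cases (R) and (C), $\lambda_{k+1}\le4\lambda_k$ for every $k\ge1$. More generally, if the curvature assumption in (R) is replaced by $\mathrm{Ric}+\nabla^2V\ge K$ with $K\in\mathbb R$, then*
$$\lambda_{k+1}-\tfrac K2\le4\left(\lambda_k-\tfrac K2\right).$$

**Theorem 3.** *There is an absolute constant $C$ such that, in cases (R) and (C),*
$$\lambda_k\le C\,(k/l)^2\lambda_l\qquad\text{for all }k\ge l\ge1.$$

The interval shows that $4$ is the best constant independent of $k$ in Theorem 2, and that the exponent $2$ in Theorem 3 is optimal. We do not determine the best constant in Theorem 3.

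### The method

Normalize $\lambda_1=1$, and write $(u,|\nabla u|)=r(\cos\theta,\sin\theta)$ for a first eigenfunction $u$. The function $r^2$ is familiar from the gradient estimates of Li–Yau [LY]. Tang and Zhang use polynomials in $u$ as test functions. We use instead
$$h=r^{k^2/2}g(\theta).$$

Pushing the eigenvalue equation and Bochner's inequality forward by $\theta$, with weight $r^{k^2}$, gives a system of two ordinary differential equations driven by two unknown nonnegative measures. One measure is the defect in Bochner's inequality. The other records the failure of the problem to be one-dimensional. We construct a phase function for which both contribute with a favourable sign. This phase runs from $0$ to $k\pi$ and yields $k+1$ test functions living on disjoint sets.

The use of a phase is inspired by the Prüfer-angle proof of the ratio bound for one-dimensional Schrödinger operators by Ashbaugh–Benguria [AB1]. Theorem 1 is proved in Sections 2–5. Theorems 2 and 3 are proved independently of it in Sections 6 and 7.

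## 2. Preliminaries

Integrals over $M$ are with respect to $\mu$, and $\|\cdot\|$ is the $L^2$ norm.

In case (C), choose smooth convex domains $M_j\supset M$ converging to $M$ in the Hausdorff metric. They satisfy a uniform cone condition, so they have uniform extension and Sobolev constants, and $\lambda_k(M_j)\to\lambda_k(M)$ for every $k$ (see [H, §2.3] or [TZ, §4]). It therefore suffices to prove Theorems 2 and 3 in the smooth case. We prove Theorem 1 directly in both cases, in order to treat equality.

**Lemma 4.** *In case (R), let $u$ be any eigenfunction with eigenvalue $\lambda>0$, and put $w=|\nabla u|$. Then $u,w\in H^1\cap L^\infty$, $w>0$ almost everywhere, and*
$$\int\nabla w\cdot\nabla\phi\le\lambda\int w\phi\qquad(0\le\phi\in H^1).\tag{1}$$
*If instead $\mathrm{Ric}+\nabla^2V\ge K$, then (1) holds with $\lambda-K$ in place of $\lambda$. In case (C), the conclusions with $K=0$ hold for at least one first eigenfunction.*

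*Proof.* In the smooth case put $w_\varepsilon=(w^2+\varepsilon)^{1/2}$. Bochner's formula gives $\frac12Lw^2\ge|\nabla^2u|^2-(\lambda-K)w^2$. Since $|\nabla w_\varepsilon|\le|\nabla^2u|$, it follows that
$$Lw_\varepsilon\ge-(\lambda-K)w^2/w_\varepsilon.$$
The outward normal derivative of $w^2$ is $-2\,\mathrm{II}(\nabla u,\nabla u)\le0$. Integrating by parts and letting $\varepsilon\to0$ gives (1).

In case (C), take normalized first eigenfunctions $u_j$ on $M_j$. Both $|u_j|$ and $w_j=|\nabla u_j|$ are subsolutions in the sense of (1). They are therefore uniformly bounded in $H^1$ and, by Moser iteration, in $L^\infty$. Along a subsequence, $u_j\to u$ locally smoothly in $M$, and $u_j\rightharpoonup u$, $w_j\rightharpoonup|\nabla u|$ in $H^1(M)$. Since $|M_j\setminus M|\to0$, we have $\|u\|=1$. The weak eigenvalue equation and (1) pass to the limit for smooth test functions on $\mathbb R^n$, and then hold in general by density.

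Finally, the zero set of an eigenfunction is null by strong unique continuation. Almost everywhere on $\{\nabla u=0\}$ we have $\nabla^2u=0$, and hence $u=0$. So $\{w=0\}$ is null. ∎

## 3. Reduction to one dimension

In Sections 3–5 we rescale so that $\lambda_1=1$, take a first eigenfunction $u$ as in Lemma 4, and fix $k\ge2$. Put $r=(u^2+w^2)^{1/2}$. Where $r>0$, define $\theta\in[0,\pi]$ by $u=r\cos\theta$ and $w=r\sin\theta$. We also write $\theta$ for the coordinate on $(0,\pi)$, and set
$$p=k^2,\qquad s=\sin\theta,\qquad c=\cos\theta,\qquad E=ps^2-1,\qquad\theta_*=\arcsin(1/k).$$
Thus $E\ge0$ exactly on $J=[\theta_*,\pi-\theta_*]$.

On $\{w>0\}$, define a unit vector field $\nu$ and a vector field $\xi$ by
$$\nabla u=-w\nu,\qquad\nabla w=u\nu+w\xi.$$
Then
$$\nabla\log r=s^2\xi,\qquad\nabla\theta=\nu+sc\,\xi.\tag{2}$$

For a function $f$ on $\{w>0\}$, let $[f]$ be the push-forward of $fr^p\mu$ under $\theta$. Set
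$$m_0=[1],\qquad m_1=[\nu\cdot\xi],\qquad m_2=[|\xi|^2].$$
These are Radon measures on $(0,\pi)$, because $r$ is bounded and $rs\xi=\nabla w-u\nu\in L^2$. The measure $m_0$ is finite. Primes on measures and BV functions denote distributional derivatives.

**Lemma 5.** *There are $X,Y\in BV_{\rm loc}(0,\pi)$ and a Radon measure $\beta\ge0$ such that*
$$X\,d\theta=m_0+sc\,m_1=[\nu\cdot\nabla\theta],\qquad Y\,d\theta=m_1+sc\,m_2=[\xi\cdot\nabla\theta],\tag{3}$$
$$X'=E\,m_1,\qquad Y'=E\,m_2+\beta.\tag{4}$$

*Proof.* Let $F=r^p\psi(\theta)$ with $\psi\in C_c^\infty(0,\pi)$. Then $F/w$ is a $C^1$ function of $(u,w)$, so it belongs to $H^1$. Testing $-Lu=u$ against $F/w$ gives
$$\int(\nu\cdot\nabla F-F\,\nu\cdot\xi)=0.\tag{5}$$
With $t=\cot\theta$ we have $\nabla t=-(1+t^2)\nu-t\xi$, and hence
$$\nabla w\cdot\nabla(F/w)-F=\big(\xi\cdot\nabla F-F|\xi|^2\big)+\big(\nu\cdot\nabla(tF)-tF\,\nu\cdot\xi\big).$$
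The last bracket has integral zero, by (5) applied to $tF$. So for $\psi\ge0$, (1) gives
$$\int(\xi\cdot\nabla F-F|\xi|^2)\le0.\tag{6}$$
By (2), $\nabla F=r^p(ps^2\psi\,\xi+\psi'\nabla\theta)$. Thus (5) and (6) say that
$$(m_0+sc\,m_1)'=Em_1,\qquad(m_1+sc\,m_2)'\ge Em_2.$$
A nonnegative distribution is a Radon measure, and a distribution whose derivative is a Radon measure is a $BV_{\rm loc}$ function. ∎

Put $D=X+scY$. From (3) and (4),
$$D\,d\theta=[|\nabla\theta|^2],\qquad D'=(p-2)s^2Y\,d\theta+sc\,\beta.\tag{7}$$
Replacing $u$ by $-u$ replaces $(\theta,X,Y,D)$ by $(\pi-\theta,X,-Y,D)$. We call this *reflection*.

**Lemma 6.** *All one-sided limits of $X$ and $D$ in $(0,\pi)$ are positive. At every continuity point $x<\pi/2$ of $X$,*
$$X(x)\sin x\,\cos^{p-1}x\le\int_{\{\theta<x\}}u^p.\tag{8}$$

*Proof.* We first show that $m_0$ charges every open interval. Since $u$ changes sign, Hopf's lemma gives an interior point $x_0$ with $u(x_0)=0$ and $w(x_0)>0$. Let $G$ be the component of $\{u>0\}$, in the interior of $M$, adjacent to $x_0$. Testing the equation against $u^q1_G$ gives
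$$q\int_Gu^{q-1}w^2=\int_Gu^{q+1}\qquad(q\ge1).$$
Hence $\inf_Gw/u=0$. The function $\theta$ is continuous on the connected set $G$ and tends to $\pi/2$ at $x_0$, so it takes every value in $(0,\pi/2)$. By reflection it takes every value in $(0,\pi)$, which proves the claim.

At $x_0$ we have $\nabla\theta=\nu\ne0$. By the coarea formula, $D$ is bounded below by a positive constant near $\pi/2$. The same is then true of $X=D-scY$. By reflection, it remains to consider $(0,\pi/2)$.

On that interval, (3) and (4) give
$$(sc^{p-1}X)'=-Ec^{p-2}m_0.$$
Testing the eigenvalue equation against $u_+^{p-1}$ gives
$$\int_{(0,\pi/2)}Ec^{p-2}\,dm_0=\int_{\{u>0\}}\big((p-1)u^{p-2}w^2-u^p\big)=0.$$
Since $X$ is bounded near $\pi/2$, it follows that
$$X(x+)\sin x\cos^{p-1}x=\int_{(x,\pi/2)}Ec^{p-2}\,dm_0=\int_{(0,x]}(-E)c^{p-2}\,dm_0.$$
The same formula holds for $X(x-)$, with the intervals $[x,\pi/2)$ and $(0,x)$. The first integral is positive if $x\ge\theta_*$, and the second is positive if $x\le\theta_*$. Thus $X(x\pm)>0$. Since $-E\le c^2$, we also obtain (8).

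By Cauchy–Schwarz, $(\int_AX\,d\theta)^2\le m_0(A)\int_AD\,d\theta$ for every compact interval $A$. Lebesgue differentiation shows that $X^2/D$, and hence $1/D$, is locally integrable. On compact subsets of $(0,\pi/2)$, (7) gives $D'\ge-C\,d\theta$. In particular $D(x+)\ge D(x-)$. If $D(x-)=0$, then $D(\theta)\le C(x-\theta)$ just to the left of $x$, contradicting the integrability of $1/D$. ∎

We may now define the locally bounded function $z=Y/D$ and the nonnegative measure
$$\sigma=\big[\,|\xi-z(\theta)\nabla\theta|^2\,\big]=m_2-\frac{Y^2}D\,d\theta.$$
By (3),
$$m_1=\frac{XY}D\,d\theta-sc\,\sigma,\qquad m_0=\frac{X^2}D\,d\theta+s^2c^2\sigma.$$
So (4) becomes
$$X'=E\frac{XY}D\,d\theta-Esc\,\sigma,\qquad Y'=E\frac{Y^2}D\,d\theta+E\sigma+\beta.\tag{9}$$

Let $g$ be locally Lipschitz on a subinterval of $(0,\pi)$, and let $h=r^{p/2}g(\theta)$. Then
$$\nabla h=r^{p/2}\Big\{\big(g'+\tfrac p2s^2zg\big)\nabla\theta+\tfrac p2s^2g\,(\xi-z\nabla\theta)\Big\}.$$
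The cross term in $|\nabla h|^2$ has zero push-forward, because $Y-zD=0$. Consequently the push-forward of $(|\nabla h|^2-ph^2)\mu$ under $\theta$ is
$$Q_g=\Big\{D\big(g'+\tfrac p2s^2zg\big)^2-p\frac{X^2}Dg^2\Big\}d\theta+Wg^2\sigma,\qquad W:=\frac{p^2}4s^4-ps^2c^2.\tag{10}$$

## 4. The phase function

Treat $(\theta,a)$ as independent variables in the region
$$0<\theta<\pi,\qquad b:=1+asc>0.$$
For each $\theta$, the admissible values of $a$ form an interval containing $0$. Define $\Theta(\theta,a)$ by the following initial value problem in $a$:
$$\Theta_a=-\frac{k^2s^2-\sin^2\Theta}{2kb},\qquad\Theta(\theta,0)=k\theta.\tag{11}$$
The numerator is bounded, so $\Theta$ exists and is smooth on the whole region. By uniqueness, $\Theta(\pi-\theta,-a)=k\pi-\Theta(\theta,a)$. Set
$$H=\frac{k+a\sin\Theta\cos\Theta}b-\Theta_\theta.$$

**Lemma 7.**

1. *$|\sin\Theta|<ks$, and hence $\Theta_a<0$.*
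2. *If $\theta\le\theta_*$, then $|\Theta|<\pi/2$. If $\theta\ge\pi-\theta_*$, then $|\Theta-k\pi|<\pi/2$.*
3. *$H(\theta,0)=0$, and $H(\theta,a)>0$ for $a\ne0$.*

*Proof.* At $a=0$, part 1 is the elementary inequality $|\sin k\theta|<k\sin\theta$. It persists for all $a$, because the values of $\Theta$ with $\sin^2\Theta=k^2s^2$ are equilibria of (11).

If $\theta\le\theta_*$, part 1 shows that $\cos\Theta$ never vanishes. Since $0<k\theta\le k\theta_*<\pi/2$, the first assertion of part 2 follows. The second follows by symmetry.

For part 3, write $S=\sin\Theta$, $C=\cos\Theta$ and $N=k^2s^2-S^2$. From (11),
$$\Theta_{\theta a}=-\frac{ksc}b+\frac{SC}{kb}\Theta_\theta+\frac{aN(c^2-s^2)}{2kb^2},$$
$$\partial_a\frac{k+aSC}b=\frac{SC}b-\frac{sc(k+aSC)}{b^2}-\frac{aN(C^2-S^2)}{2kb^2}.$$
Subtract the first identity from the second, and substitute $\Theta_\theta=(k+aSC)/b-H$. This gives
$$\begin{aligned}
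b^2\Big(H_a-\frac{SC}{kb}H\Big)
&=(ksc+SC)\,b-(k+aSC)\Big(sc+\frac{SC}k\Big)-\frac ak N(1-s^2-S^2)\\
&=\frac ak\Big\{k^2s^2c^2-S^2C^2-(k^2s^2-S^2)(1-s^2-S^2)\Big\}\\
&=\frac{k^2-1}k\,a\,s^2S^2.
\end{aligned}$$
Clearly $H(\theta,0)=0$. For fixed $\theta$, the zeros of $S$ are isolated by part 1. After multiplication by a positive integrating factor, $H$ is therefore strictly decreasing for $a<0$ and strictly increasing for $a>0$. ∎

Where $\cos\Theta\ne0$, put $R=-k\tan\Theta$. Equation (11) gives
$$bR_a=\frac{ps^2}2+\frac E{2p}R^2.$$
Substituting this and the definition of $H$, we obtain
$$bR_\theta+R^2-aR+p=\frac{kbH}{\cos^2\Theta}\ge kbH,\tag{12}$$
$$E(bR_a-scR)-W=\frac{(ER-psc)^2}{2p}+\frac{p(p-2)}4s^4,\tag{13}$$
$$R_a>0.\tag{14}$$
These relations control the $d\theta$, $\sigma$ and $\beta$ terms of (9), respectively.

From now on we take $a=Y/X$. This is admissible, since $b=D/X>0$ by Lemma 6. The *jump segment* at $\theta$ is the segment from $(X,Y)(\theta-)$ to $(X,Y)(\theta+)$, which may be a single point. By convexity, $X>0$ and $X+scY>0$ all along it. Define the nonnegative measure
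$$\delta=kX\,H(\theta,Y/X)\,d\theta+\frac{p(p-2)}4s^4\sigma.$$

**Lemma 8.** *Let $I\subset(0,\pi)$ be an open interval such that $\cos\Theta(\theta,Y/X)\ne0$ along the jump segment at every $\theta\in I$. Put $Z=XR(\theta,Y/X)$, and let $g>0$ solve*
$$\frac{g'}g=\frac{Z-\frac p2s^2Y}D.\tag{15}$$
*Then $Z\in BV_{\rm loc}(I)$, $g$ is locally Lipschitz, and*
$$Q_g+g^2\delta\le(g^2Z)'\qquad\text{as measures on }I.\tag{16}$$

*Proof.* Over a compact subinterval of $I$, the union of the jump segments is compact, and $\mathcal Z(\theta,X,Y)=XR(\theta,Y/X)$ is smooth in a neighbourhood of it. We apply the BV chain rule [AFP, Theorem 3.96]. It gives the usual formula for the nonatomic part of the derivative. At an atom, the partial derivatives are averaged along the jump segment.

We have $\mathcal Z_X=R-aR_a$ and $\mathcal Z_Y=R_a$. By (9),
$$Z'=\frac{X^2}D(bR_\theta+EaR)\,d\theta+E(bR_a-scR)\,\sigma+R_a\,\beta,$$
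with the last two coefficients averaged at atoms. Since (13) and (14) hold at every point of every jump segment,
$$Z'\ge\frac{X^2}D(bR_\theta+EaR)\,d\theta+\Big(W+\frac{p(p-2)}4s^4\Big)\sigma.$$
From (15) and (10),
$$2Z\frac{g'}g=\frac{X^2}D(2R^2-ps^2aR),\qquad Q_g=g^2\Big\{\frac{X^2}D(R^2-p)\,d\theta+W\sigma\Big\}.$$
Using $E-ps^2=-1$, we conclude that
$$(g^2Z)'-Q_g\ge g^2\Big\{\frac{X^2}D(bR_\theta+R^2-aR+p)\,d\theta+\frac{p(p-2)}4s^4\sigma\Big\}.$$
Now use (12) and $bX^2/D=X$. ∎

## 5. Proof of Theorem 1

### 5.1. Choosing $k+1$ intervals

Let $\Phi_\pm(\theta)=\Theta(\theta,a(\theta\pm))$. The function $\Phi_-$ is left-continuous and $\Phi_+$ is right-continuous.

Parametrize the jump segment at $\theta$ affinely by $[0,1]$. By (9), the derivative of $a=Y/X$ along it is
$$\frac{E\,(X+scY)\,\sigma(\{\theta\})+X\,\beta(\{\theta\})}{X^2}.$$
For $\theta\in J$ this is nonnegative, so $\Theta$ is nonincreasing along the segment. Hence $\Phi_+\le\Phi_-$ on $J$. It follows that $\Phi_-$ is upper semicontinuous on $J$ and $\Phi_+$ is lower semicontinuous on $J$.

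Put $\ell_j=(j-\frac12)\pi$. For $0\le j\le k$, define
$$\omega_j=\min\{\theta\in J:\Phi_-(\theta)\ge\ell_{j+1}\},\qquad
\alpha_j=\sup\{\theta\in J:\theta<\omega_j,\ \Phi_+(\theta)\le\ell_j\}.$$

By Lemma 7(2), the first set is nonempty for $j<k$ and never contains $\theta_*$. If it is empty for $j=k$, put $\omega_k=\pi$. Left-continuity gives
$$\Phi_-(\omega_j)=\ell_{j+1}\qquad\text{whenever }\omega_j<\pi.\tag{17}$$
In particular $\omega_0<\dots<\omega_k$.

For $j\ge1$ the second set contains $\omega_{j-1}$. If it is empty for $j=0$, put $\alpha_0=0$. By (17), $\alpha_j<\omega_j$. If $\alpha_j>0$, lower semicontinuity gives $\Phi_+(\alpha_j)\le\ell_j$, so $\alpha_j<\pi-\theta_*$ by Lemma 7(2). Right-continuity then gives
$$\Phi_+(\alpha_j)=\ell_j\qquad\text{whenever }\alpha_j>0.\tag{18}$$

The intervals $I_j=(\alpha_j,\omega_j)$, $0\le j\le k$, are therefore nonempty and disjoint. Along every jump segment over $I_j$ we have $\ell_j<\Theta<\ell_{j+1}$. Over $I_j\cap J$ this follows from the definitions and from monotonicity along the segment. Over $I_j\setminus J$ it follows from Lemma 7(2).

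So Lemma 8 applies on each $I_j$ and gives a function $g_j$. Define
$$h_j=r^{p/2}g_j(\theta)\ \text{ on }\{\theta\in I_j\},\qquad h_j=0\ \text{ elsewhere}.$$
This function is nonzero, because $m_0(I_j)>0$.

### 5.2. The endpoints

**Lemma 9.** *Each $h_j$ belongs to $H^1(M)$, and*
$$\int|\nabla h_j|^2-p\int h_j^2\le-\int_{I_j}g_j^2\,d\delta\le0.\tag{19}$$

*Proof.* We drop the index $j$. Below, $x<y$ are points of $I$ which are not atoms of $\sigma+\beta$. By (16),
$$Q_g([x,y])+\int_{[x,y]}g^2\,d\delta\le(g^2Z)(y)-(g^2Z)(x).\tag{20}$$
Fix $y$, and fix a smooth cutoff $\eta$ which equals $1$ on $[0,y]$ and vanishes near $[\omega,\pi]$. We claim that
$$\eta(\theta)h\in H^1(M),\qquad\liminf_{x\downarrow\alpha}(g^2Z)(x)\ge0.\tag{21}$$
Reflection changes the sign of $Z$ and gives the corresponding statements at $\omega$. The lemma then follows by letting $x\downarrow\alpha$ and $y\uparrow\omega$ in (20). In the proof of (21), constants are independent of $x$.

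*Case $\alpha>0$.* Near $\alpha$, the functions $X^{\pm1}$, $D^{\pm1}$ and $Y$ are bounded. By (18), $Z\to+\infty$ at $\alpha$. By (15), $g$ is increasing near $\alpha$, and so it is bounded there. Hence (10) gives
$$Q_g([x,y])\ge\frac12\int_x^yDg'^2\,d\theta-C.$$
Together with (20), this shows that $g'\in L^2(\alpha,y)$ and that $g^2Z$ is bounded near $\alpha$. In particular $g(\alpha+)=0$.

The functions $r^{p/2}\eta(\theta)(g(\theta)-\varepsilon)_+$, extended by zero, are Lipschitz functions of $(u,w)$. By (10) they are bounded in $H^1$, and they converge to $\eta(\theta)h$ as $\varepsilon\to0$. This proves (21).

*Case $\alpha=0$.* For small $x$, define
$$h_x=\begin{cases}g(x)\,(u/\cos x)^{p/2}&\text{on }\{\theta<x\},\\ \eta(\theta)h&\text{elsewhere},\end{cases}
\qquad T_x=\int_{\{\theta<x\}}h_x^2.$$
Each $h_x$ is a Lipschitz function of $(u,w)$, so $h_x\in H^1$. Moreover,
$$\int_{\{\theta<x\}}|\nabla h_x|^2\le\frac{p^2}4\tan^2x\;T_x.$$
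By (8), $g(x)^2X(x)\le T_x\cot x$. By Lemma 7(1), $|R(x,a)|\le p\sin x/\sqrt{1-p\sin^2x}$. So for small $x$,
$$|(g^2Z)(x)|\le2p\,T_x.\tag{22}$$
Combining these estimates with (20) gives
$$\|\nabla h_x\|^2\le C(1+\|h_x\|^2).$$

Since $\theta>0$ almost everywhere, $h_x\to\eta(\theta)h$ almost everywhere as $x\to0$. Suppose that $\|h_x\|\to\infty$ along a sequence $x\to0$. By Rellich's theorem, a subsequence of $h_x/\|h_x\|$ converges in $L^2$ to a function of norm one. It also converges to zero almost everywhere, a contradiction.

Thus $h_x$ stays bounded in $H^1$ as $x\to0$. It follows that $\eta(\theta)h\in H^1$ and that $h_x\to\eta(\theta)h$ in $L^2$. Hence $T_x\to0$, and (22) gives (21). ∎

### 5.3. The inequality and its equality case

The nonzero functions $h_0,\dots,h_k$ live on disjoint sets. They are therefore orthogonal both in $L^2$ and for the Dirichlet form. By (19) and the min–max principle,
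$$\lambda_k\le p=k^2.$$

Suppose now that $\lambda_k=p$. Choose a nonzero $f=\sum_j\gamma_jh_j$ orthogonal to the eigenfunctions of indices $0,\dots,k-1$. Then
$$0\le\int(|\nabla f|^2-pf^2)\le-\sum_j\gamma_j^2\int_{I_j}g_j^2\,d\delta\le0.$$
So $f$ is an eigenfunction, and in particular it is nonzero almost everywhere. Therefore all $\gamma_j$ are nonzero, the sets $\{\theta\in I_j\}$ cover $M$ up to a null set, and $\delta(I_j)=0$ for every $j$.

Since $p>2$, the definition of $\delta$ and Lemma 7(3) give $\sigma(I_j)=0$ and $Y=0$ almost everywhere on $I_j$. Thus $m_2(I_j)=0$, and $\xi=0$ almost everywhere on $M$. By (2), the $H^1$ function $r$ is constant.

On $\{w>0\}$ we now have $|\nabla\theta|=1$, and $Lu=-u$ gives $L\theta=0$. Bochner's formula for $\theta$ yields $\nabla^2\theta=0$, and then $\nabla V\cdot\nabla\theta=0$.

In case (R), the parallel unit field $\nabla\theta$ is tangent to $\partial M$. Its flow identifies $\{w>0\}$ isometrically with $(0,\pi)\times\{u=0\}$, and $V$ is constant along the flow.

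In case (C), $\theta$ is locally affine. By analyticity, $u=r\cos x_1$ in suitable Euclidean coordinates. The Neumann condition says that $n_1\sin x_1=0$ almost everywhere on $\partial M$, where $n_1$ is the first component of the unit normal. Hence $\partial_1 1_M=0$ in each slab $j\pi<x_1<(j+1)\pi$. By convexity, $M$ is a right cylinder whose length is a multiple of $\pi$. Since $\lambda_1=1$, the length is $\pi$.

The eigenvalues of $(0,\pi)\times M'$ are the numbers $i^2+\lambda_j(M')$ with $i,j\ge0$. So $\lambda_1=1$ and $\lambda_k=k^2$ hold exactly when $\lambda_1(M')\ge k^2$. This also proves the converse. ∎

## 6. Proof of Theorem 2

The function $u^2$, and the estimate (23) with $K=0$, also appear in the proof of $\lambda_2\le4\lambda_1$ in [TZ]. Here we use one more spectral moment, which removes the need for any orthogonality conditions.

Rescale so that $\lambda_k=1$, and keep the notation $K$ for the rescaled curvature bound. Let $-Lu=u$ with $u\neq0$, and put
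$$w=|\nabla u|,\qquad A=\int u^4,\qquad B=\int w^4.$$
Testing against $u^3$ gives $\int u^2w^2=A/3$. Lemma 4 with $\phi=w$ gives $K\le1$. With $\phi=w^3$ it gives
$$\int|\nabla w^2|^2\le\tfrac43(1-K)B.\tag{23}$$

The function $u^2$ satisfies the Neumann condition, and $-Lu^2=2(u^2-w^2)\in H^1$. Expand $u^2=\sum a_j\varphi_j$ in an orthonormal eigenbasis, and put $S_i=\sum_j\lambda_j^ia_j^2$. Then
$$S_1=\int|\nabla u^2|^2=\tfrac43A,\qquad S_2=4\int(u^2-w^2)^2=\tfrac43A+4B.$$
Also $\int\nabla u^2\cdot\nabla w^2=2\int(u^2-w^2)w^2=\frac23A-2B$. Hence
$$S_3=4\int|\nabla(u^2-w^2)|^2=16B+4\int|\nabla w^2|^2\le\gamma(S_2-S_1),\qquad\gamma=\frac{16-4K}3.$$
With $q(x)=x^2-\gamma(x-1)$, this says that $\sum_j\lambda_jq(\lambda_j)a_j^2\le0$.

Since $u^2$ is nonconstant, some $\lambda_j>0$ satisfies $q(\lambda_j)\le0$. As $q>0$ on $(0,1]$, we have $\lambda_j>1$, and so $j\ge k+1$. Finally,
$$q\big(4-\tfrac32K\big)=\tfrac14K^2\ge0,\qquad4-\tfrac32K\ge\tfrac\gamma2,$$
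so both roots of $q$ are at most $4-\frac32K$. Therefore $\lambda_{k+1}\le\lambda_j\le4-\frac32K$. ∎

## 7. Proof of Theorem 3

We work in case (R). Let $\mathcal N(\Lambda)=\#\{j\ge0:\lambda_j\le\Lambda\}$.

**Proposition 10.** *There is an absolute constant $c_0>0$ with the following property. If at least $d\geq1$ eigenvalues, counted with multiplicity, lie in $[\frac14,1]$, then*
$$\mathcal N(96m)\ge c_0\,d\sqrt m\qquad\text{for every integer }m\ge1.$$

The proof uses the isotropy of the spectral embedding, as in Lee–Oveis Gharan–Trevisan [LOT]. Step 2 is modelled on the monotonicity formula for one-dimensional varifolds.

*Proof.* Let $F=(f_1,\dots,f_d)$ consist of corresponding orthonormal eigenfunctions. Put
$$v=|F|,\qquad w=\Big(\sum_i|\nabla f_i|^2\Big)^{1/2},\qquad\chi=\min(v,w).$$
Then
$$|LF|\le v,\qquad|\nabla v|\le w,\qquad\|v\|^2=d,\qquad d/4\le\|w\|^2\le d.$$
Since $|\nabla w|^2\le\sum_i|\nabla|\nabla f_i||^2$, Lemma 4 also gives $\|\nabla w\|\le\|w\|$.

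**Step 1: a lower bound for $\|\chi\|$.** Let $\eta=(1-v/w)_+$, with $\eta=0$ where $w=0$. The map $\eta F$ is Lipschitz. Testing the eigenvalue equations against it gives
$$\int\eta w^2\le\int\eta v^2-\int v\,\nabla v\cdot\nabla\eta.$$
On $\{v<w\}$ we have $\eta v^2\le\chi w$ and $|v\nabla v\cdot\nabla\eta|\le\chi(w+|\nabla w|)$. Since $(1-\eta)w^2=\chi w$, we obtain
$$\|w\|^2\le\int\chi(3w+|\nabla w|)\le4\|\chi\|\,\|w\|.$$
Thus
$$\|\chi\|^2\ge\|w\|^2/16\ge d/64.\tag{24}$$

**Step 2: small balls in the image carry little energy.** Fix $z\in\mathbb R^d\setminus\{0\}$ and $0<\varepsilon\le\frac14$. Put
$$\varrho=|F-z|,\qquad\zeta(t)=\min\{t/\varepsilon,\ |z|,\ (2|z|-4t)_+\}.$$
Test the eigenvalue equations against $\zeta(\varrho)(F-z)/\varrho$. Since $\zeta(t)/t$ is nonincreasing and $|\nabla\varrho|\le w$, we get
$$\int\zeta'(\varrho)\,w^2\le\int\zeta(\varrho)\,v,$$
where $\zeta'$ is the right derivative. On $\{\varrho<|z|/2\}$ we have $|z|\le2v$. Therefore
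$$\int_{\{\varrho<\varepsilon|z|\}}w^2\le\varepsilon\int_{\{\varrho<|z|/2\}}(4w^2+2v^2).\tag{25}$$

If $|F(y)-z|<|z|/2$, then $|z|^2\le\frac43\,(z\cdot F(y)/v(y))^2$. By orthonormality, $\int(F\cdot e)^2=1$ for every unit vector $e$. Now take $z=\pm F(x)$ in (25), multiply by $v(x)^2$, and integrate in $x$. For either sign, Fubini's theorem gives
$$\iint v(x)^2w(y)^2\,1_{\{|F(y)\mp F(x)|<\varepsilon v(x)\}}\le\tfrac43\,\varepsilon\int(4w^2+2v^2)\le8\varepsilon d.\tag{26}$$

**Step 3: a kernel estimate.** Where $v(x)v(y)>0$, define
$$\kappa(x,y)=\frac{2F(x)\cdot F(y)}{v(x)^2+v(y)^2}\in[-1,1].$$
Let $\Pi$ be the measure $\chi(x)^2\chi(y)^2\kappa^2\,\mu\otimes\mu$. Its total mass is at most $\iint(F(x)\cdot F(y))^2=d$.

If $1-|\kappa|<t$ and $v(x)\ge v(y)$, then $|F(y)\mp F(x)|<\sqrt{2t}\,v(x)$ for one of the signs. By symmetry in $x,y$ and (26),
$$\Pi\{1-|\kappa|<t\}\le32\,d\sqrt{2t}$$
for $t\le1/32$. For larger $t$ the same bound follows from the total mass. Since $\kappa^{2m-2}\le e^2e^{-2m(1-|\kappa|)}$, the layer-cake formula gives
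$$\iint\chi(x)^2\chi(y)^2\kappa^{2m}\le\frac{C_0\,d}{\sqrt m},\tag{27}$$
with $C_0$ absolute.

**Step 4: counting eigenvalues.** For $z\ne0$, let $\mathbf e(z)\in L^2((0,\infty);\mathbb R^d)$ be the function $\tau\mapsto\sqrt2\,z\,e^{-\tau|z|^2}$. Then
$$\langle\mathbf e(z),\mathbf e(z')\rangle=\frac{2z\cdot z'}{|z|^2+|z'|^2}.$$
In particular $|\mathbf e|=1$ and $|d\mathbf e|^2=|dz|^2/|z|^2$.

Define the Hilbert-space-valued Lipschitz map $\psi=\chi\,\mathbf e(F)^{\otimes m}$, with $\psi=0$ where $F=0$. It satisfies $|\psi|=\chi$ and $\langle\psi(x),\psi(y)\rangle=\chi(x)\chi(y)\kappa^m$. Moreover,
$$|\nabla\psi|^2=|\nabla\chi|^2+m\chi^2w^2/v^2\le|\nabla v|^2+|\nabla w|^2+mw^2.$$
By (24), $\|\nabla\psi\|^2\le(m+2)\|w\|^2\le48m\|\psi\|^2$.

Expand $\psi=\sum_j\psi_j\varphi_j$ in an orthonormal eigenbasis, with Hilbert-space coefficients $\psi_j$. Markov's inequality and (24) give
$$\sum_{\lambda_j\le96m}|\psi_j|^2\ge\tfrac12\|\psi\|^2\ge\frac d{128}.$$
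On the other hand, by (27),
$$\sum_j|\psi_j|^4\le\sum_{i,j}\langle\psi_i,\psi_j\rangle^2=\iint\langle\psi(x),\psi(y)\rangle^2\le\frac{C_0d}{\sqrt m}.$$
Cauchy–Schwarz now yields $\mathcal N(96m)\ge d\sqrt m/(128^2C_0)$. ∎

To prove Theorem 3, normalize $\lambda_l=1$. For $i\ge0$, let $d_i$ be the number of indices $1\le j\le l$ with $\lambda_j\in(4^{-i-1},4^{-i}]$. Since $\sum_id_i=l$, some $i$ satisfies $d_i\ge2^{-i-1}l$.

Rescale the eigenvalues by $4^i$ and apply Proposition 10 with $m=4^iq^2$, where $q$ is a positive integer. In the original normalization this gives
$$\mathcal N(96q^2)\ge c_0\,l\,q/2.$$
Choose $q=\lceil2(k+1)/(c_0l)\rceil$. Then $\mathcal N(96q^2)\ge k+1$, so $\lambda_k\le96q^2\le C(k/l)^2$. ∎
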